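\documentclass[a4paper,reqno,11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\ua}{{\underline a}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\div}{\operatorname{div}}

\begin{document}

\title[The second correlation coefficient and collapsing vortices]{The second correlation coefficient and collapsing vortices for the Ginzburg-Landau equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By results of Esposito and Kurzke, the correlation term of Ovchinnikov and Sigal vanishes on every forceless vortex configuration. For solutions with vortices of degree $\pm1$ we compute the term that takes its place. It has order $L^{-4}\ln L$ in the intervortex distance $L$, and its coefficient never vanishes. We use it to answer a question of Pacard and Rivi\`ere: for fixed generic boundary data, a singularity of any degree $d$ at a critical point of the renormalized energy is the limit of $d^2$ collapsing simple vortices. For $d=2$ we find the exact shape and rate of the collapse. In the unit ball with datum $e^{id\theta}$, where it had been conjectured for $d=2$, we show that such a collapse is impossible.
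\end{abstract}

\maketitle

\section{Introduction}
In the Ginzburg-Landau description of a superconductor, an equilibrium state is a complex-valued solution of $-\Delta u=k^2u(1-|u|^2)$. Its zeroes are the vortices, and each of them has a core of size $1/k$. In $\R^2$, where one takes $k=1$, there is a radial solution $U_n$ of every degree $n$. A solution with $\int(1-|U|^2)^2<\infty$ satisfies $|U|\to1$ at infinity and $\int(1-|U|^2)^2=2\pi(\deg U)^2$ \cite{BMR}. If its degree is $\pm1$, then it equals $U_{\pm1}=S(|x|)e^{\pm i\theta}$ up to a translation and a constant phase \cite{Mir2}.

\medskip\noindent Ovchinnikov and Sigal \cite{OvSi} proposed to break the radial symmetry by placing distant vortices in a forceless configuration, that is, one with $\sum_{m\ne j}\frac{n_m}{a_j-a_m}=0$ for all $j$. The size of the configuration was to be fixed by a correlation term $A(\ua)$, homogeneous of degree $-2$. Esposito \cite{Esp} proved that $A=0$ for the centered regular polygons and concluded that higher-order expansions are required. Kurzke \cite{Kur} then proved that $A=0$ for all forceless configurations. A non-radial entire solution, of degree $8$ or $9$, has recently been found in another way by Chen, Liu, Wei and Yang \cite{CLWY}. Their compactness step rests on an expansion of the potential energy with a strict sign, for symmetric vortices drifting apart on a cone. This is the closest precedent of our first result.

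\medskip\noindent We work with the Dirichlet problem
\begin{equation}\label{GL}
\left\{\begin{array}{ll}-\Delta u=k^2u(1-|u|^2)&\hbox{in }\Omega\\ u=g&\hbox{on }\partial\Omega\end{array}\right.
\end{equation}
as $k\to+\infty$. Here $\Omega\subset\C$ is smooth, bounded and simply connected, and $g:\partial\Omega\to S^1$ is smooth and independent of $k$. Given distinct points $a_j\in\Omega$ and non-zero integers $n_j$ with sum $\deg g$, let $e^{i\vartheta}\prod_j(\frac{z-a_j}{|z-a_j|})^{n_j}$, with $\vartheta$ harmonic, be the canonical harmonic map with trace $g$. Set
$$f_\ua(z)=\sum_j\frac{n_j}{z-a_j}+2i\partial_z\vartheta,\qquad f_\ua(a_j+z)=\frac{n_j}{z}+\gamma_j+\beta_jz+O(z^2).$$
The renormalized energy $W$ of \cite{BBH} has gradient $\nabla_{a_j}W=-2\pi n_j\bar\gamma_j$.

\medskip\noindent We say that a sequence of solutions $u_k$ of \eqref{GL} has \emph{simple vortices} $a_1,\dots,a_K$ if these are its only zeroes, their number $K\ge2$ and their degrees $n_j=\pm1$ do not depend on $k$, and
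$$kl\to+\infty,\qquad l:=\min_{j\ne m}|a_j-a_m|.$$
We also require that $k^2\int_\Omega(1-|u_k|^2)^2\le C$ and that $|u_k|\ge\frac12$ outside a fixed compact subset of $\Omega$. Both conditions are automatic in star-shaped domains \cite[Ch.~X]{BBH}. The vortices \emph{collapse} if $l\to0$. Their \emph{second correlation coefficient} is
$$B(\ua)=\sum_{j=1}^K|\beta_j|^2 .$$

\begin{theorem}\label{T1}
Let $u_k$ have collapsing simple vortices, and let $\Omega'\Subset\Omega$ be a smooth simply connected domain containing their limit points. Then $C^{-1}\le l^4B(\ua)\le C$ and
\begin{equation}\label{main}
k^2\int_{\Omega'}(1-|u_k|^2)^2=2\pi K+(36\pi+o(1))\,B(\ua)\,\frac{\ln(kl)}{k^4}+\frac{\mathcal A_k}{k^2},
\end{equation}
where $\mathcal A_k=O(1)$ is an explicit boundary term, determined by $u_k$ and $\nabla u_k$ on $\partial\Omega'$.
\end{theorem}

\noindent No symmetry is assumed, and the vortices may cluster at several scales. Since the potential term is the derivative of the energy with respect to $\ln k$, up to a factor, the term $A$ would enter \eqref{main} at order $(kl)^{-2}$. Its absence is the result of \cite{Esp,Kur}, here for actual solutions. The term we find corresponds formally to the energy $-\frac{9\pi}2B(\ua)k^{-4}\ln(kl)$, so a forceless cluster always attracts itself.

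\medskip\noindent Solutions of \eqref{GL} near a non-degenerate critical point of $W$ with degrees $\pm1$ were constructed in \cite{LiLi,PaRi,DKM}, and their vortices stay apart. Pacard and Rivi\`ere \cite[p.~12]{PaRi} asked whether vortices can collapse. The attempt described in \cite{Esp} stopped precisely because $A=0$. The sign in \eqref{main} allows us to give a positive answer in every degree. For a critical point $\underline p=(p_\alpha)$ of $W$ with degrees $d_\alpha\neq0$, let
$$h_\alpha(z)=f_{\underline p}(p_\alpha+z)-\frac{d_\alpha}z .$$
This function is holomorphic near $0$, and $h_\alpha(0)=0$.

\begin{theorem}\label{T2}
There are non-zero polynomials $\mathcal R_d$ on $\C^{d^2-1}$, $d\in\mathbb Z\setminus\{0\}$, with $\mathcal R_{\pm1}=1$ and $\mathcal R_{\pm2}(t_1,t_2,t_3)=t_2$, such that the following holds for all $\Omega$ and $g$. Let $\underline p$ be an isolated critical point of $W$ at which $\nabla W$ has non-zero Brouwer index, with degrees $d_\alpha$ not all equal to $\pm1$. Assume that
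\begin{equation}\label{generic}
\mathcal R_{d_\alpha}\big(h_\alpha'(0),\dots,h_\alpha^{(d_\alpha^2-1)}(0)\big)\ne0\qquad\hbox{for all }\alpha .
\end{equation}
Then for all large $k$ problem \eqref{GL} has a solution $u_k$ with $K=\sum_\alpha d_\alpha^2$ collapsing simple vortices. Exactly $\frac12d_\alpha(d_\alpha\pm1)$ vortices of degree $\pm1$ converge to $p_\alpha$.
\end{theorem}

\noindent The number $d_\alpha^2$ is forced by the known balance condition for clusters (see \cite{CoMi,Ser}). Every critical point satisfies the assumptions after an arbitrarily small change of $g$. Indeed, replacing $g$ by $ge^{i\Im\Pi}$, where $\Pi$ is a polynomial with $\Pi'(p_\alpha)=0$ for all $\alpha$, adds $\Pi'$ to every $f_\ua$. This keeps $\underline p$ critical and moves the derivatives of the $h_\alpha$ at will, and the Hessian determinant of $W$ is a non-trivial real polynomial in the $\Pi''(p_\alpha)$. In degree two the collapse can be described completely.

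\begin{theorem}\label{T3}
Let $\deg g=2$, and let $u_k$ have four simple vortices $a_0,\dots,a_3$, with $n_0=-1$, converging to a point $p$. Assume that $h(z)=f_p(p+z)-\frac2z$ has $h''(0)\ne0$. Then $a_1,a_2,a_3$ form asymptotically an equilateral triangle centered at $a_0$, and
$$h''(0)(a_j-a_0)^3=(8+o(1))\frac{\ln (kl)}{(kl)^4}\quad(j=1,2,3),\qquad l^7=\frac{24+o(1)}{7|h''(0)|}\,\frac{\ln k}{k^4}.$$
\end{theorem}

\noindent For example, take the unit ball and $g=e^{i(2\theta+t\sin3\theta)}$. The origin is a non-degenerate critical point and $h=3tz^2$. For each $t\ne0$ we get a collapsing triangle, with $l^7\sim\frac{4\ln k}{7|t|k^4}$. Such a triangle had been conjectured for $t=0$ (see \cite{PaRi,Esp}). In that case it does not exist, so \eqref{generic} cannot be dropped in any degree.

\begin{theorem}\label{T4}
Let $\Omega$ be the unit ball and $g=e^{id\theta}$, $d\ge2$. Every sequence of solutions with simple vortices has $K<d^2$.
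\end{theorem}

\noindent This disproves the conjecture in the regime $kl\to+\infty$ considered in \cite{Esp}. We do not exclude four zeroes lying in a single core, $kl=O(1)$. That case is tied to the classification of entire solutions of degree two, which we leave open.

\section{The second correlation coefficient}
\noindent We write $\langle\xi,\xi'\rangle=\Re(\bar\xi\xi')$ and $\partial=\partial_z$, and we pass to subsequences without notice. Recall that $S'>0$ and that $w_0:=1-S^2=r^{-2}+O(r^{-4})$, an expansion which can be differentiated \cite{HeHe}. The operator
$$\mathbb Lv=-\Delta v-w_0v+2\langle U_1,v\rangle U_1$$
is non-negative on $C_c^\infty(\R^2,\C)$ \cite{Mir1,DFK}. The bounded solutions of $\mathbb Lv=0$ are the real combinations of $iU_1,\partial_1U_1,\partial_2U_1$ \cite[Theorem 3.2]{PaRi}, which we call Jacobi fields. We will use this in the following form:
\begin{itemize}
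\item[(J)] if $\mathbb Lv=0$, $e^{-i\theta}v=\sum v_m(r)e^{im\theta}$, and $\Re v_0$ and each $v_m$, $m\ne0$, are bounded, then $v$ is a Jacobi field.
\end{itemize}
Indeed, $\mathbb L$ decouples $\Re v_0$, $\Im v_0$ and the pairs $(v_m,v_{-m})$. Moreover $\Im v_0$ is a multiple of $S$, being a regular solution of the same linear ODE.

\medskip\noindent Set $D=k\Omega$, $b_j=ka_j$, $L=kl$, $r(x)=\min_j|x-b_j|$ and $f(x)=\frac1kf_\ua(\frac xk)$. In view of the next section we allow a real potential in the rescaled equation. Fix a radial non-increasing $\zeta\in C_c^\infty(B_{1/2})$, $\zeta\not\equiv0$, and consider
\begin{equation}\label{eq}
\Delta u+(1-|u|^2-\Lambda)u=0\hbox{ in }D,\quad u=g(\tfrac\cdot k)\hbox{ on }\partial D,\quad \Lambda=\sum_j\lambda_j\cdot\nabla\zeta(x-b_j),
\end{equation}
with $\lambda_j\in\R^2$. Let $w=1-|u|^2$. A sequence of solutions is \emph{admissible} if:
\begin{itemize}
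\item the $a_j$ stay in a compact subset of $\Omega$, $L\to\infty$ and $\lambda\to0$;
\item $\int_Dw^2\le C$, and $|u|\ge\frac12$ on $\{r\ge R_0\}$ for a fixed $R_0$;
\item $u(b_j+\cdot)\to U_{n_j}$ in $C^\infty_{\rm loc}$ up to constant phases, with $n_j=\pm1$.
\end{itemize}
Then $|u|\le2$ by the maximum principle, and $u$ has exactly $K$ zeroes, at distance $o(1)$ from the $b_j$.

If $u_k$ has simple vortices, then $u=u_k(\frac\cdot k)$ is admissible with $\lambda=0$. Indeed, the limit of $u(b_j+\cdot)$ is an entire solution of finite potential energy and degree $n_j$ vanishing at $0$, so \cite{Mir2} applies. Limits at points far from the $b_j$ and from $\partial D$ have degree $0$, hence modulus $1$ by \cite{BMR}.

\medskip\noindent From now on $u$ is admissible and $\Omega'\Subset\Omega$ contains the limit points of the $a_j$. The current $\mathbf J=\langle iu,\nabla u\rangle$ is divergence free in $D$. Write $u=\rho e^{i\varphi}$ and $F=2i\partial\varphi$. Where $r\ge1$ we have
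\begin{equation}\label{polar}
\div(\rho^2\nabla\varphi)=0,\qquad\Delta\rho=\rho(|\nabla\varphi|^2-w).
\end{equation}

\begin{lemma}\label{L1}
Uniformly in $k\Omega'\cap\{r\ge1\}$ there hold $F=f+o(r^{-1})$ and, for all $m\geq 0$, $\nabla^mF=O(r^{-1-m})$ and $\nabla^mw=O(r^{-2-m})$.
\end{lemma}
\begin{proof}
Let $\Theta$ be the phase of the rescaled canonical map, so that $2i\partial\Theta=f=O(r^{-1})$. The function $\psi=\varphi-\Theta$ is single-valued on $\{r\ge1\}$ and vanishes on $\partial D$. For fixed $R\ge R_0$,
$$\int_{r>R}\rho^2|\nabla\psi|^2=\int_{r>R}(\mathbf J-\nabla\Theta)\cdot\nabla\psi+\int_{r>R}w\nabla\Theta\cdot\nabla\psi .$$
The field $\mathbf J-\nabla\Theta$ is divergence free and has no flux through the circles $\partial B_R(b_j)$, on which the oscillation of $\psi$ tends to $0$. So the first term on the right is $o(1)$. The second is at most $CR^{-1}\|\nabla\psi\|_{L^2(r>R)}$. Since $R$ is arbitrary and $\nabla\psi\to0$ on $\{1\le r\le R\}$, we get $\|\nabla\psi\|_{L^2(r>1)}\to0$.

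Let $x\in k\Omega'$ with $r(x)$ large, and let $R=cr(x)$ with $c$ small. Then $\int_{B_{2R}(x)}|\nabla\varphi|^2$ is small. Testing the second equation of \eqref{polar} with $1-\rho$ times a squared cut-off, we see that $\int_{B_R(x)}|\nabla u|^2$ is small too. As $|w|\le2|\Delta u|$ there, Bochner's formula gives $-\Delta|\nabla u|^2\le C|\nabla u|^4$. The small-energy estimate for this inequality \cite{Sch} yields $|\nabla u|\le C/R$ in $B_{R/2}(x)$.

We conclude by the bootstrap of \cite{BBH1}. After rescaling the ball to unit size, $Z=R^2(1-\rho)$ solves
$$-R^{-2}\Delta Z+\rho(1+\rho)Z=\rho|\nabla\varphi|^2,$$
so it is locally bounded, by comparison with exponential barriers. Suppose that $Z$ and $\nabla\varphi$ are bounded in $C^m_{\rm loc}$. By \eqref{polar}, $\rho$ and $\nabla\varphi$ are then bounded in $C^{m+1,1/2}_{\rm loc}$, and the same barriers bound $\nabla^{m+1}Z$. This proves the derivative estimates, and $F-f=o(r^{-1})$ follows by interpolation.
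\end{proof}

\noindent As in \cite[Ch.~VII]{BBH}, we use the Hopf differential $\omega=-4\,\partial u\,\partial\bar u$. Set $V=\frac12w^2$. Lemma \ref{L1} and \eqref{polar} show that
\begin{equation}\label{far}
\omega-F^2,\quad w-|F|^2,\quad V,\quad\bar\partial F\qquad\hbox{are }O(r^{-4}).
\end{equation}
Equation \eqref{eq} gives $\bar\partial\omega+\partial V=\Lambda\partial w$. Define the forces $P_j=\frac1{2\pi}\int_{B_1(b_j)}\Lambda\partial w$. Since $\int\zeta'w_0'\,r\,dr>0$, we have $C^{-1}|\lambda_j|\le|P_j|\le C|\lambda_j|$. If $D'$ contains exactly the vortices with index in $I$, and $r\geq1$ on $\partial D'$, Stokes' formula gives
\begin{align}
\oint_{\partial D'}(\omega\,dz-Vd\bar z)&=4\pi i\sum_{j\in I}P_j,\label{force}\\
\frac1i\oint_{\partial D'}z(\omega\,dz-Vd\bar z)&=\int_{D'}w^2+4\pi\sum_{j\in I}b_jP_j+O(|\lambda|).\label{poho}
\end{align}
The residue of $f^2$ at $b_j$ is $2n_j\gamma_j/k$. Take $D'=\bigcup_{j\in I}B_R(b_j)\subset k\Omega'$, where $R\to\infty$ and the other vortices are at distance at least $3R$ from those in $I$. By Lemma \ref{L1}, \eqref{far} and \eqref{force},
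\begin{equation}\label{force2}
\sum_{j\in I}\Big(P_j-\frac{n_j\gamma_j}k\Big)=o\Big(\frac1R\Big).
\end{equation}

\medskip\noindent The cancellation found in \cite{Esp,Kur} has an exact counterpart: when $\lambda=0$, the function $|\omega|^2-V^2$ is a Jacobian. Let $D'\subset k\Omega'$ be smooth and simply connected, and suppose that for some $R\ge cL$
\begin{equation}\label{good}
|\partial D'|\le CR,\qquad r\ge cR\hbox{ on }\partial D'.
\end{equation}
Let $G=\frac1{\pi z}*(\mathbf 1_{D'}\Lambda\partial w)=O(\frac{|\lambda|}{1+r})$. The form $(\omega-G)dz-Vd\bar z$ is closed in $D'$. Hence it equals $d\Phi$ for some $\Phi$, and
\begin{equation}\label{area}
\int_{D'}\big(|\omega-G|^2-V^2\big)=\frac1{2i}\oint_{\partial D'}\bar\Phi\,d\Phi=O(R^{-2}+|\lambda|^2),
\end{equation}
because $\oint|d\Phi|\le C(R^{-1}+|\lambda|)$. Setting $Q(u)=w^2+V^2-|\omega|^2$, we obtain
\begin{equation}\label{wQ}
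\int_{D'}w^2=\int_{D'}Q(u)+O(R^{-2}+|\lambda|+|\lambda|^2\ln R).
\end{equation}
In the same way $\int_{\R^2}Q(U_1)=\int_{\R^2}w_0^2=2\pi$.

The advantage of $Q$ is that it decays like $r^{-6}$. Indeed, where $r\ge1$ we have
$$|\omega|^2=(\rho^2|\nabla\varphi|^2-|\nabla\rho|^2)^2+(\nabla w\cdot\nabla\varphi)^2,\qquad|\nabla u|^2=w(1-w)-\tfrac12\Delta w,$$
and therefore
\begin{equation}\label{Q}
\begin{aligned}
Q&=2w^3+w\Delta w+Q_8,\\
Q_8&=\frac{w|\nabla w|^2}{1-w}-\Big(w^2+\frac{\Delta w}2+\frac{|\nabla w|^2}{2(1-w)}\Big)^2+\frac{w^4}4-(\nabla w\cdot\nabla\varphi)^2 .
\end{aligned}
\end{equation}

\medskip\noindent To integrate $Q$ we need a finer description near one vortex $b_j$. Up to conjugating $u$, assume $n_j=1$. Move the origin to the zero of $u$ near $b_j$, write $r=|x|$, and fix the phase so that $\partial u(0)>0$. Let $\ell$ be a small fixed multiple of $L$. For $1\le r\le4\ell$ put $\psi=\varphi-\theta$ and $\varrho=\rho-S$.

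We write $v=\cO(\mu(r))$ if, for every $R$, the $C^{2,1/2}$ norm of $v(R\,\cdot)$ on the relevant part of $\{1\le|x|\le2\}$ is at most $C\mu(R)$. We fix a radial cut-off $\chi$, equal to $0$ in $B_1$ and to $1$ outside $B_2$.

\begin{lemma}\label{L2}
Let $M=L^{-2}+|\lambda|$. Then $u-U_1=O(M)$ in every $C^m(B_3)$, and there is $\beta=k^{-2}\beta_j+o(L^{-2})=O(L^{-2})$ such that for $1\le r\le4\ell$
\begin{equation}\label{neck}
F=\frac1z+\beta z+\cO\Big(M+\frac{r^2}{L^3}\Big),\qquad\varrho=-\Re(\beta e^{2i\theta})+\cO\Big(\frac Mr+\frac r{L^3}\Big).
\end{equation}
\end{lemma}
\begin{proof}
Let $N$ be the largest of $\|u-U_1\|_{L^\infty(B_4)}$ and the best constants in $\nabla\psi=\cO(r)$ and $\varrho=\cO(1)$. It is bounded by Lemma \ref{L1}. We first prove the statement with $M'=M+N$ in place of $M$. In $B_3$ it follows from interior elliptic estimates.

The field $\mathbf e=\nabla(\chi\psi)-(\mathbf J-S^2\nabla\theta)$ satisfies $\Delta(\chi\psi)=\div\mathbf e$. It is $O(M')$ in $C^3(B_3)$, and for $r\ge2$
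$$\mathbf e=w\nabla\psi+(w-w_0)\nabla\theta=\cO(M'/r).$$
Cut $\mathbf e$ off between $r=3\ell$ and $r=4\ell$. The operator $\nabla\Delta^{-1}\div$ preserves these bounds, by Schauder estimates and the bound $C|x-y|^{-2}$ on its kernel. Hence
\begin{equation}\label{H}
F-\frac1z=2i\partial\psi=H(z)+\cO(M'/r),\qquad1\le r\le2\ell,
\end{equation}
with $H$ holomorphic in $B_{3\ell}$. On $|z|=2\ell$ we have $H=O(1/L)$. So, by Cauchy's estimates, $\beta:=H'(0)=O(L^{-2})$ and $H=H(0)+\beta z+\cO(r^2L^{-3})$ for $r\le\ell$. Evaluating \eqref{H} at $r=2$ gives $H(0)=O(M')$. This is the first formula in \eqref{neck}; for $r\ge\ell$ both formulas follow from Lemma \ref{L1}.

Next, \eqref{polar} gives
\begin{equation}\label{varrho}
-\Delta\varrho+(\rho^2+\rho S+S^2-1+r^{-2})\varrho=-\rho(2\nabla\theta\cdot\nabla\psi+|\nabla\psi|^2).
\end{equation}
The coefficient of $\varrho$ is $2+\cO(r^{-2})$. By the first formula and $\nabla\psi=\cO(1/r)$, the right-hand side is $-2\Re(\beta e^{2i\theta})+\cO(M'/r+rL^{-3})$. Thus $-\Delta+2$ maps $\varrho+\Re(\beta e^{2i\theta})$, cut off at both ends, to a function which is $\cO(M'/r+rL^{-3})$. The kernel of $(-\Delta+2)^{-1}$ decays exponentially, so convolution with it preserves this bound. This is the second formula.

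We claim that $N\le CM$. Suppose instead that $N/M\to\infty$. By what we have just proved, the region $r\ge R$ contributes at most $C(N/R+L^{-2})$ to the definition of $N$, so $N$ is attained in a fixed ball. Hence $(u-U_1)/N$ converges in $C^\infty_{\rm loc}$ to a solution $v\not\equiv0$ of $\mathbb Lv=0$, with $v(0)=0$ and $\Im\partial v(0)=0$. By \eqref{H} and the second formula, for $r\ge1$,
$$v=e^{i\theta}(\varrho_\infty+iS\psi_\infty),\qquad\varrho_\infty=\cO(1/r),\qquad\nabla\psi_\infty=\mathbf c+\cO(1/r),$$
with $\mathbf c\in\R^2$. By Green's formula, $\oint_{\partial B_R}\langle\partial_rv,\partial_mU_1\rangle-\langle v,\partial_r\partial_mU_1\rangle=0$ for $m=1,2$. As $R\to\infty$ this tends to $2\int_0^{2\pi}(\mathbf c\cdot x)\partial_m\theta\,d\theta$, so $\mathbf c=0$. Then $\partial_\theta\psi_\infty$ is bounded, and $v$ is a Jacobi field by (J). The conditions at $0$ force $v=0$, a contradiction.

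Finally, since $M'\to0$, Lemma \ref{L1} and \eqref{H} give $H=f-\frac1{z-b_j}+o(1/L)$ on $|z|=2\ell$. Therefore $\beta=k^{-2}\beta_j+o(L^{-2})$.
\end{proof}

\begin{proposition}\label{P}
If $D'$ satisfies \eqref{good} and contains exactly the vortices with index in $I$, then
$$\int_{D'}Q(u)=2\pi|I|+36\pi\frac{\ln L}{k^4}\sum_{j\in I}|\beta_j|^2+o\Big(\frac{\ln L}{L^4}\Big)+O(|\lambda|).$$
\end{proposition}
\begin{proof}
Both $Q(u)$ and $Q(U_1)$ are $O(r^{-6})$. So it suffices to show, in the notation of Lemma \ref{L2}, that
\begin{equation}\label{goal}
\int_{B_\ell}\big(Q(u)-Q(U_1)\big)=36\pi|\beta|^2\ln L+O(\mu),\qquad\mu:=L^{-4}+|\lambda|.
\end{equation}
By \eqref{Q} and Lemma \ref{L2} the integrand is $O(M(1+r)^{-4})$, which settles the case $|\lambda|\ge L^{-2}$. Assume then that $M\le2L^{-2}$.

We need angular means, denoted by $[\,\cdot\,]$, to second order. Let $\mathcal L=-\partial_r^2-\frac1r\partial_r+r^{-2}+3S^2-1$ and $v_0=\Re[e^{-i\theta}(u-U_1)]$. By \eqref{eq} we have $\mathcal Lv_0=O(\mu)$ on $(0,3)$, and $[\varrho]=v_0+O(L^{-4})$ in $C^2([1,3])$. Since $[\nabla\theta\cdot\nabla\psi]=0$, the mean of \eqref{varrho} is
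$$\mathcal L[\varrho]=-S[|\nabla\psi|^2]+O(L^{-4})=-|\beta|^2r^2+O(L^{-4}r+L^{-5}r^3).$$
Hence $Y=(1-\chi)v_0+\chi[\varrho]+\frac12|\beta|^2r^2$ satisfies
$$\mathcal LY=O(\mu+L^{-4}r+L^{-5}r^3),\qquad Y(0)=0,\qquad Y(\ell)=O(L^{-5}\ell^3).$$
As $\mathcal LS=2S^3$, the positive functions $\Gamma_s=(1+r^2)^{s/2}+CS$, $s=0,1,3$, satisfy $\mathcal L\Gamma_s\ge(1+r^2)^{s/2}$ for $C$ large. By comparison $Y=O(\mu+L^{-4}r+L^{-5}r^3)$. It follows that $v_0e^{i\theta}=O(\mu)$ in $C^1(B_2)$. For $\tilde w=w-w_0=-2S\varrho-\varrho^2$ and $1\le r\le\ell$ we get
\begin{equation}\label{wt}
\tilde w=2\Re(\beta e^{2i\theta})+\cO(L^{-2}r^{-1}+L^{-3}r),\qquad[\tilde w]=|\beta|^2r^2+O(\mu+L^{-4}r+L^{-5}r^3).
\end{equation}

The functional $\int(1-\chi)Q(u)$ is polynomial in $(u,\nabla u)$. It is invariant under $u\mapsto e^{-i\tau}u(e^{i\tau}x)$ and $u\mapsto\overline{u(\bar x)}$, so its differential at $U_1$ only sees the part $v_0e^{i\theta}$ of $u-U_1$. Thus the core contributes $O(\mu)$ to \eqref{goal}.

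It remains to integrate $Q(u)-Q(U_1)$ against $\chi(x)(1-\chi(2x/\ell))$, and we expand \eqref{Q} around $U_1$. The term $(\nabla w\cdot\nabla\varphi)^2$ has no linear part, because $\nabla w_0\cdot\nabla\theta=0$. The linear part of $Q$ is therefore a combination of $\tilde w$, $\partial_r\tilde w$ and $\Delta\tilde w$ with radial coefficients. We integrate by parts; by \eqref{wt} the derivatives of the cut-off contribute $O(\mu)$. What is left has angular mean
$$\big(6w_0^2+2\Delta w_0+O(r^{-6})\big)[\tilde w]=14|\beta|^2r^{-2}+O(\mu r^{-3}+L^{-5}r^{-1}).$$
Each of $w,\nabla w,\Delta w,\nabla\varphi$ is perturbed by $O(r^2L^{-2})$ times its bound in Lemma \ref{L1}. So the nonlinear part of $Q_8$ is $O(L^{-4}r^{-4})$, and by \eqref{wt} the nonlinear part of $Q$ has mean
$$[6w_0\tilde w^2+\tilde w\Delta\tilde w+2\tilde w^3]+O(L^{-4}r^{-4})=(12-8)|\beta|^2r^{-2}+O(L^{-4}r^{-3}+L^{-5}r^{-1}).$$
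The sum $18|\beta|^2r^{-2}$ integrates to $36\pi|\beta|^2\ln L+O(L^{-4})$, and the errors integrate to $O(\mu)$.
\end{proof}

\begin{lemma}\label{L3}
Suppose that $l=|a_1-a_2|\to0$ and $L\lambda\to0$. Let $I_0$ be the set of $j$ with $|a_j-a_1|=O(l)$. Then $l\gamma_j\to0$ for all $j$, and $\sum_{j\in I_0}|\beta_j|^2\ge cl^{-4}$.
\end{lemma}
\begin{proof}
The first claim is \eqref{force2} with $I=\{j\}$ and $R=L/3$. We have $lf_\ua(a_1+lz)\to f_\infty=\sum_{j\in I_0}\frac{n_j}{z-q_j}$, with at least two poles. If the second claim fails, then $f_\infty=\frac{n_j}{z-q_j}+O((z-q_j)^2)$ at each pole. Since $n_j^3=n_j$, the function $f_\infty''-2f_\infty^3$ is entire and tends to $0$ at infinity, so it vanishes. Integrating, we find $f_\infty'=\pm f_\infty^2$. Then $1/f_\infty$ is affine and $f_\infty$ has only one pole, a contradiction.
\end{proof}

\noindent Theorem \ref{T1} now follows from \eqref{area}, Proposition \ref{P} and Lemma \ref{L3}, applied with $\lambda=0$, $D'=k\Omega'$ and $R=k$. The boundary term is $\mathcal A_k=\frac{k^2}{2i}\oint_{\partial D'}\bar\Phi\,d\Phi$, and the bound $l^4B\le C$ is clear.

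\section{The collapsing solutions}
\noindent To prove Theorem \ref{T2} we first solve \eqref{eq} for arbitrary positions of the vortices, and then find positions with $\lambda=0$ by a degree argument. The first step is a reduction in the spirit of \cite{DKM}. It has to be uniform as the vortices collapse, but no precise error estimate is needed.

\begin{proposition}\label{red}
Fix $n_j=\pm1$ with sum $\deg g$, and let $\ua$ vary among the configurations lying in a fixed compact subset of $\Omega$ with $kl\ge L_0$. If $L_0$ is large, \eqref{eq} has a solution $(u,\lambda)\in H^1\times\R^{2K}$ depending continuously on $\ua$. Every sequence of these solutions with $kl\to\infty$ is admissible.
\end{proposition}
\begin{proof}
Let $U=e^\varpi\prod_jU_{n_j}(x-b_j)$, where $\varpi$ is the complex harmonic function for which $U=g(\frac\cdot k)$ on $\partial D$. Then $\Re\varpi=O(k^{-2})$ and $\nabla\varpi=O(k^{-1})$. We look for $u=e^{i\sigma}(U+\phi)$ with $y=(\sigma,\phi)$ in
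$$X=\{(\sigma,\phi)\in H_0^1(D,\R)\times H^1_0(D,\C):\,-\Delta\sigma=\langle iU,\phi\rangle\},$$
normed by $\|y\|^2=\int|\nabla\sigma|^2+|\nabla\phi|^2+2|\phi|^2$. The constraint gives $\|\nabla\sigma\|_{H^1}\le C\|y\|$. Since $H^1\subset L^4$, the energy
$$\mathcal E(y)=\int_D\frac12|\nabla(U+\phi)+i(U+\phi)\nabla\sigma|^2+\frac14(1-|U+\phi|^2)^2$$
is a quartic polynomial on $X$ whose non-constant coefficients are uniformly bounded.

Its linear part is $\int\langle iU,\nabla U\rangle\cdot\nabla\sigma-\langle\Delta U+(1-|U|^2)U,\phi\rangle$. From $\langle iU,\nabla U\rangle$ we may subtract the divergence-free field $\nabla\Im\varpi+\sum_j\langle iU_{n_j},\nabla U_{n_j}\rangle(x-b_j)$. Both coefficients are then bounded by $C\sum_{j\ne m}(1+|x-b_j|)^{-1}(1+|x-b_m|)^{-1}$, whose $L^2$ norm tends to $0$. Thus $\|d\mathcal E(0)\|\to0$ as $L\to\infty$.

The Hessian at $0$ is
\begin{align*}
\mathcal Q(y)&=\int|\nabla\phi+iU\nabla\sigma|^2+2\langle i\phi,\nabla U\rangle\cdot\nabla\sigma-(1-|U|^2)|\phi|^2+2\langle U,\phi\rangle^2\\
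&=\|y\|^2+\int(|U|^2-1)(3|\phi|^2+|\nabla\sigma|^2)+4\langle i\phi,\nabla U\rangle\cdot\nabla\sigma ,
\end{align*}
where the second line uses the constraint. Let $\mathcal M_j(y)=\int\langle U,\phi\rangle\nabla\zeta(x-b_j)$. We claim that $\mathcal Q\ge c\|\cdot\|^2$ on $\ker\mathcal M$ for $L$ large.

If not, there is a sequence with $L\to\infty$, $\|y\|=1$, $\mathcal M(y)=0$ and $\mathcal Q(y)\le o(1)$. Let $y^j$ be its weak limit around $b_j$, with $\sigma$ taken modulo constants. Let $\mathcal Q_j$ be the form obtained by replacing $U$ and $D$ by $U_{n_j}$ (up to a phase) and $\R^2$. The coefficients of the last integral decay away from the vortices, and $(\phi,\nabla\sigma)$ converges in $L^2_{\rm loc}$. Hence
\begin{equation}\label{split}
\Big(1-\sum_j\|y^j\|^2\Big)+\sum_j\mathcal Q_j(y^j)\le0,
\end{equation}
where the bracket is non-negative. Say $n_j=1$. On unconstrained pairs in $C_c^\infty$, the first expression for $\mathcal Q_j$ equals $\int\langle\mathbb Lv,v\rangle$ with $v=\phi+i\sigma U_1$. By density it is non-negative whenever $\nabla\sigma\in L^2$ and $\phi\in H^1$. So all terms in \eqref{split} vanish, and the function $v$ associated with $y^j=(\sigma,\phi)$ solves $\mathbb Lv=0$.

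The Fourier coefficients of $\phi\in H^1$, and those of non-zero order of $\sigma$, are bounded for $r\ge1$. By (J), $v$ is a Jacobi field, and $\mathcal M_j=0$ leaves only $v=icU_1$. Then $\phi=i(c-\sigma)U_1$, so $\sigma-c\in H^1$ and $(-\Delta+S^2)(\sigma-c)=0$. Hence $\|y^j\|=0$ for all $j$. This contradicts \eqref{split} and proves the claim.

The elements $(0,U\partial_m\zeta(x-b_j))$ of $X$ provide a uniformly bounded right inverse of $\mathcal M$. Therefore the system
$$d\mathcal E(y)[y']+\int\Lambda\langle U+\phi,\phi'\rangle=0\quad\forall\,y'=(\sigma',\phi')\in X,\qquad\mathcal M(y)=0$$
has a uniformly invertible linearization at $(y,\lambda)=0$. By the contraction principle it has a unique solution in a ball of fixed radius, and $\|y\|+|\lambda|\le C\|d\mathcal E(0)\|\to0$. The solution is continuous in $\ua$, because $y\mapsto\phi+i\sigma U$ identifies $X$ with $H^1_0(D,\C)$ in a way that depends continuously on $\ua$.

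Given $v\in H^1_0$, solve $-\Delta\sigma'+\langle U,U+\phi\rangle\sigma'=\langle iU,v\rangle$ in $H^1_0$. This is possible because $-\Delta+|U|^2$ is uniformly coercive and $\phi$ is small. With $\phi'=v-i\sigma'(U+\phi)$ we get $y'\in X$, and the corresponding variation of $u$ is $e^{i\sigma}v$. So $u$ solves \eqref{eq}. By the maximum principle and elliptic estimates, $u$ and its derivatives are uniformly bounded. Together with $\|y\|\to0$, this gives admissibility.
\end{proof}

\medskip\noindent We now define $\mathcal R_d$. By a \emph{splitting} of $d$ in a holomorphic field $h$ we mean $s\ge2$ distinct points $q_\nu$ and non-zero integers $D_\nu$ such that
\begin{equation}\label{splitting}
\sum_\nu D_\nu=d,\qquad\sum_\nu D_\nu^2=d^2,\qquad\sum_{\mu\ne\nu}\frac{D_\mu}{q_\nu-q_\mu}+h(q_\nu)=0\quad\forall\,\nu .
\end{equation}
Call $h_*$, with $h_*(0)=0$, \emph{$d$-generic} if there is no sequence of splittings with $q\to0$ and $h\to h_*$ uniformly near $0$. For $d=\pm1$ this always holds.

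For $|d|\geq2$ there are finitely many choices of $s\le d^2$ and $(D_\nu)$. Fix one of them. After a translation we may assume $q_s=0$. Let $\Pi_q$ be the unique polynomial of degree less than $s$ which satisfies the last equations of \eqref{splitting} in place of $h$. The closure of the graph of the rational map $q\mapsto\Pi_q$ is an irreducible variety of dimension $s-1$. Its fibre over $q=0$ is a proper subvariety, so it has dimension at most $s-2$.

Along a sequence of splittings as above, $\Pi_q$ is the Lagrange interpolant of $h$. It therefore converges to the Taylor polynomial of $h_*$ of degree $s-1$, which must lie in that fibre. This is a non-trivial polynomial condition on $(h_*'(0),\dots,h_*^{(s-1)}(0))\in\C^{s-1}$. We let $\mathcal R_d$ be the product of these polynomials, so that \eqref{generic} implies that each $h_\alpha$ is $d_\alpha$-generic. We check in Section \ref{S4} that one can take $\mathcal R_{\pm2}=t_2$.

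\medskip\noindent Fix $\alpha$ and write $d=d_\alpha$. There are small $0<2\delta_1<\delta_0$ such that $d$ has no splitting with $|q_\nu|\le\delta_1$ in any field with
\begin{equation}\label{near}
\|h-h_\alpha\|_{L^\infty(B_{\delta_0})}\le\delta_1 .
\end{equation}
Let $I_\alpha$ be a set of $d^2$ indices, with signs $n_j$ adding up to $d$. Single out one index, denoted by $0$, with $n_0=(-1)^{d-1}\operatorname{sign}d$. For distinct points $y_j\in\overline{B_{\delta_1}}$ with $y_0=0$, and complex numbers $\eta_{jm}=\eta_{mj}$, set
$$E_j(y;h,\eta)=\sum_{m\in I_\alpha\setminus\{j\}}\frac{n_jn_m-\eta_{jm}}{y_j-y_m}+n_jh(y_j).$$
For $J\subset I_\alpha$ let $d_J=\sum_{j\in J}n_j$, and let $\eta(J)$ be the sum of $\eta_{jm}$ over the pairs $\{j,m\}\subset J$.

Consider a sequence of solutions of $E=0$, with $h$ satisfying \eqref{near} and $\eta\to\eta^*$. Let $J$ be the set of all indices whose points converge to a given $q$. Passing to the limit in $\sum_{j\in J}(y_j-q)E_j=0$ gives $d_J^2-|J|=2\eta^*(J)$, and the left-hand side is an even integer. If $\eta^*=0$, the equations $\sum_{j\in J}E_j=0$ show that the limit points, with degrees $d_J$, form a splitting unless there is only one of them. We conclude that:
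\begin{itemize}
\item[(a)] if $\eta\to0$, then $y\to0$;
\item[(b)] if $0<|\eta^*(J)|<1$ whenever $|J|\ge2$, then no two points $y_j$ have the same limit.
\end{itemize}
Let $\hat E(y;h,\eta)$ consist of the components $j\ne0$ of $E(y;\hat h,\eta)$, where $\hat h=h-\frac1d\sum_mn_mh(y_m)$. The components of $E(y;\hat h,\eta)$ add up to $0$, so $\hat E=0$ is equivalent to $E(y;\hat h,\eta)=0$.

\begin{lemma}\label{L4}
Let $|d|\ge2$, let $\delta>0$ be small, and then let $\eta_0>0$ be small. If $\eta_{jm}=\eta_0$ for all $j,m$, then $\hat E(\cdot\,;h_\alpha,\eta)$ has a compact zero set and positive degree in $\{y:\ |y_j|<\delta,\ y_j\hbox{ distinct}\}$.
\end{lemma}
\begin{proof}
The set $\mathcal N=\{\eta:\ |\eta_{jm}|<2\eta_0,\ \eta(J)\ne0\hbox{ for }|J|\ge2\}$ is connected, being a polydisc minus complex hyperplanes. By (a) and (b), the zero set is compact, locally uniformly for $\eta\in\mathcal N$, so the degree is constant on $\mathcal N$. As $\hat E$ is holomorphic in $y$, it suffices to find one $\eta\in\mathcal N$ for which there is a zero.

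We nest the polygons of \cite{Esp}. For $\nu=2,\dots,|d|$, put $2\nu-1$ points of sign $(-1)^{\nu-1}n_0$ at the vertices of a regular polygon of radius $t^{|d|+1-\nu}$ centered at $y_0=0$. This uses $d^2$ points in all, of total degree $d$. The points inside the $\nu$-th polygon have total degree $(-1)^\nu(\nu-1)n_0$. Hence, at each of its vertices,
$$y_j\hat E_j(y;h_\alpha,0)\to\frac{(2\nu-1)-1}2-(\nu-1)=0\qquad\hbox{as }t\to0 .$$
Fix $t$ small. Let $y$ vary near this configuration and let $\eta'=(\eta_{jm})_{j,m\ne0}$ vary near $0$. The equation $\hat E_j=0$ then determines $\eta_{j0}$ as a holomorphic function of $(y,\eta')$, with $|\eta_{j0}|<2\eta_0$.

It remains to see that no $\eta(J)$ with $|J|\geq 2$ vanishes identically in $(y,\eta')$. This is clear if $0\notin J$. If $0\in J\ne I_\alpha$, take $j\in J\setminus\{0\}$ and $m\notin J$. Then $\partial\eta(J)/\partial\eta_{jm}=-y_j/(y_j-y_m)\ne0$. Finally, $\sum_jy_jE_j=0$ gives $\eta(I_\alpha)=\sum_jn_jy_j\hat h_\alpha(y_j)$. For distinct $j,m\neq0$, its mixed derivative in $y_j,y_m$ is $-\frac{n_jn_m}d(h_\alpha'(y_j)+h_\alpha'(y_m))$, which vanishes identically only if $h_\alpha\equiv0$. But the zero field is not $d$-generic, because the centered $(2|d|-1)$-gon is a splitting at every size.
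\end{proof}

\medskip\noindent We can now prove Theorem \ref{T2}. Place the vortices at $a_j=\xi_\alpha+y_j$ for $j\in I_\alpha$. Let $\kappa=5^{-K-2}$ and
$$\mathcal D_k=\{(\xi,y):\ |\xi_\alpha-p_\alpha|<\delta,\ |y_j|<\delta,\ kl>k^\kappa\}.$$
By Proposition \ref{red}, the map $\mathcal P=(kP_j)_j$ is continuous on $\overline{\mathcal D_k}$, and its zeroes give solutions of \eqref{GL}. Set
$$h_\alpha^\ua(z)=f_\ua(\xi_\alpha+z)-\sum_{j\in I_\alpha}\frac{n_j}{z-y_j},\qquad T_\alpha(\xi,y)=\sum_{j\in I_\alpha}n_jh^\ua_\alpha(y_j),$$
so that $\mathcal P_j^0:=n_j\gamma_j=E_j(y;h^\ua_\alpha,0)$. The functions $h_\alpha^\ua$ and $T_\alpha$ extend continuously to colliding $y_j$, and $T_\alpha(\xi,0)=-\frac1{2\pi}\overline{\nabla_{\xi_\alpha}W(\xi)}$.

Choose $\delta<\delta_1$ so small that Lemma \ref{L4} applies, that $\underline p$ is the only critical point with $|\xi_\alpha-p_\alpha|\le\delta$, and that
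$$\|h^\ua_\alpha-h_\alpha\|_{L^\infty(B_{\delta_0})}+\|h_\alpha\|_{L^\infty(B_\delta)}\le\frac{\delta_1}{2K}\qquad\hbox{on }\overline{\mathcal D_k}.$$
All the fields below then satisfy \eqref{near}.

\medskip\noindent We first claim that there are $c_\alpha$ and $\epsilon_{jm}=\epsilon_{mj}$, tending to $0$ uniformly on $\overline{\mathcal D_k}$, such that
\begin{equation}\label{tree}
\mathcal P_j=E_j(y;h^\ua_\alpha+c_\alpha,\epsilon),\qquad j\in I_\alpha .
\end{equation}
Define $c_\alpha$ by $d_\alpha c_\alpha=\sum_{j\in I_\alpha}(\mathcal P_j-\mathcal P_j^0)$. It is $o(1)$ by \eqref{force2}. The numbers $e_j=\mathcal P_j-\mathcal P^0_j-n_jc_\alpha$ add up to $0$ on $I_\alpha$. Take a spanning tree of minimal length on the points $y_j$. Removing an edge $\{j,m\}$ leaves two components, whose distance is $|y_j-y_m|$ by minimality. If $J$ is the one containing $j$, put
$$\epsilon_{jm}=-(y_j-y_m)\sum_{j'\in J}e_{j'},$$
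and put $\epsilon_{jm}=0$ off the tree. These numbers are symmetric, are $o(1)$ by \eqref{force2}, and satisfy \eqref{tree}.

\medskip\noindent Let $\Xi_j=\sum_{m\in I_\alpha\setminus\{j\}}(y_j-y_m)^{-1}$, fix a small $\eta_0\in(0,K^{-2})$, and consider the homotopies
\begin{equation}\label{hom}
\mathcal P-s\eta_0\Xi,\qquad(1-s)\mathcal P+s\mathcal P^0-\eta_0\Xi,\qquad s\in[0,1].
\end{equation}
By \eqref{tree}, for $k$ large their zeroes solve $E(y;h^\ua_\alpha+o(1),\eta)=0$ with $|\eta_{jm}|<2\eta_0$. By (a), $y$ is then as small as we wish if $\eta_0$ is small. Summing the equations gives $T_\alpha(\xi,y)=o(1)$, so $\xi$ is as close to $\underline p$ as we wish. Hence a zero on $\partial\mathcal D_k$ must have $kl=k^\kappa$. For the second homotopy this is excluded by (b), since there $\eta_{jm}\to\eta_0$.

\medskip\noindent For the first homotopy we use the correlation term. Suppose that along a sequence
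$$L=|b_1-b_2|=k^\kappa,\qquad P_j=s\eta_0\sum_{m\in I_\alpha\setminus\{j\}}\frac1{b_j-b_m}\quad\hbox{for all $\alpha$ and $j\in I_\alpha$}.$$
Then $|\lambda|\le Cs/L$. Move the origin to $b_1$. For one of the values $T=L^{5^m}$, $m=1,\dots,K$, the annulus $T\le|x|<T^5$ contains no vortex; note that $T^5\le k^{1/5}$. Let $I$ be the set of $j$ with $|b_j|<T$.

We apply the Cauchy-Pompeiu formula to $F$ on $T^2<|x|<T^4$, using \eqref{far}. On the inner circle $F\,dz=i\,d\varphi-\partial_\nu\varphi\,|dz|$, and $(1-w)\nabla\varphi$ has no flux, so $\oint F\,dz=2\pi id_I+O(T^{-4})$. We obtain $F=d_I/z+O(T^{-4})$ on $|z|=T^3$. With $D'=B_{T^3}$, the left-hand side of \eqref{poho} is therefore $2\pi d_I^2+O(L^{-5})$. Moreover,
$$\sum_{j\in I}b_jP_j=\frac{s\eta_0}2\big(|I|(|I|-1)+o(1)\big).$$
Inserting \eqref{wQ} and Proposition \ref{P} into \eqref{poho}, we arrive at
$$d_I^2-|I|=s\eta_0\big(|I|(|I|-1)+o(1)\big)+18\,\frac{\ln L}{k^4}\sum_{j\in I}|\beta_j|^2+o\Big(\frac{\ln L}{L^4}\Big).$$
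The left-hand side is an integer and the right-hand side has modulus less than $1$, so both vanish. Since $|I|\ge2$, this forces $s\to0$, hence $L\lambda\to0$. By Lemma \ref{L3} the right-hand side is then strictly positive, a contradiction.

\medskip\noindent So $\mathcal P$ has the same degree on $\mathcal D_k$ as $\mathcal P^0-\eta_0\Xi$. After a linear isomorphism of the target, the latter map has components $T_\alpha(\xi,y)$ and $\hat E(y;h_\alpha^\ua,\eta_0)$. Deform linearly $T_\alpha(\xi,y)$ into $T_\alpha(\xi,0)$ and, inside $\hat E$, the field $h^\ua_\alpha$ into $h_\alpha$. As before, (a) and (b) exclude zeroes on the boundary. The resulting map is a product. Up to sign, its degree is the index of $\nabla W$ at $\underline p$ times the degrees in Lemma \ref{L4}, so it is not zero.

Thus $\mathcal P$ vanishes somewhere in $\mathcal D_k$ for every large $k$. At these points \eqref{tree} and (a) give $y\to0$, and then $\xi\to\underline p$. The corresponding solutions are admissible, so they have simple vortices at $a_j+o(1/k)$. This proves Theorem \ref{T2}.

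\section{The triangle and the unit ball}\label{S4}
\noindent Let $a_0=0$ and $a_1,a_2,a_3\to0$, with $n_0=-1$ and $n_1=n_2=n_3=1$, and set $\tau=a_1a_2a_3$. Suppose that
\begin{equation}\label{four}
\sum_{m\ne j}\frac{n_m}{a_j-a_m}+H(a_j)=O\Big(\frac\varsigma l\Big),\qquad j=0,\dots,3,
\end{equation}
where $l^2\le\varsigma\to0$ and $H$ is holomorphic and uniformly bounded in a fixed disc. We claim that
\begin{equation}\label{shape}
H(0)=O(\varsigma/l),\quad\sum_ja_j=O(\varsigma l),\quad\sum_ja_j^2=O(\varsigma l^2),\quad a_j^3=\tau+O(\varsigma l^3)\ \ (j\ge1).
\end{equation}
The limit configuration $I_0$ at scale $l$ around a closest pair is forceless. So $d_{I_0}^2=|I_0|\ge2$, and $I_0$ contains all four points. Summing \eqref{four} with weights $n_j$ gives the first estimate, after which $H$ can be dropped from \eqref{four}. Following Tkachenko's polynomial method, write $\Pi=\prod_{j\ge1}(z-a_j)=z^3+e_2z^2+e_1z-\tau$. For $j\ge1$ the sum in \eqref{four} equals
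$$\frac{\Pi''(a_j)}{2\Pi'(a_j)}-\frac1{a_j}=-\frac{e_2a_j+e_1}{a_j\Pi'(a_j)}.$$
Hence $e_2=O(\varsigma l)$ and $e_1=O(\varsigma l^2)$, which gives \eqref{shape}. In particular the triangle is asymptotically equilateral and $|\tau|\sim l^3$.

\medskip\noindent A splitting of $d=2$ has degrees $(-1,1,1,1)$, and after a translation it satisfies \eqref{four} with zero right-hand side. Take $\varsigma=l^2$. Summing with weights $n_ja_j$, we find
$$0=\sum_{j\ge1}a_jH(a_j)=\frac32H''(0)\tau+O(l^4),$$
so $H''(0)\to0$. The case $d=-2$ follows by changing all signs. This justifies the choice $\mathcal R_{\pm2}=t_2$.

\medskip\noindent To prove Theorem \ref{T3}, we return to the variables of $\Omega$, with $a_0=0$. We keep the letters $r,w,\varphi,F$ for the corresponding quantities. By Lemma \ref{L3} we have $l\gamma_j\to0$, so all mutual distances are of order $l$, as above. Let $\theta_j=\arg(z-a_j)$ and
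$$\mathbf e=w\nabla\varphi-\sum_jn_jw_0(k|z-a_j|)\nabla\theta_j .$$
The currents of $u_k$ and of the $U_{n_j}(k(z-a_j))$ are divergence free, so $\Delta(\varphi-\sum_jn_j\theta_j)=\div\mathbf e$ in the sense of distributions. Lemmas \ref{L1} and \ref{L2} give $|\mathbf e|\le C\min(L^{-2}r^{-1},k^{-2}r^{-3})$, and $|\nabla\mathbf e|\le Ck^{-2}r^{-4}$ for $r\ge1/k$. In a small fixed disc $B_{3c}$ we thus have $\int|\mathbf e|\le ClL^{-2}$ and $\int|z||\mathbf e|\le Ck^{-2}\ln k$. Applying $\partial\Delta^{-1}\div$ to a cut-off of $\mathbf e$, we get
$$F=\sum_j\frac{n_j}{z-a_j}+H+\mathcal T,$$
with $H$ holomorphic in $B_{2c}$. The remainder satisfies $\mathcal T=O(L^{-2}/l)$ where $r=l/3$, and
$$\mathcal T=\frac{\mu}{z^2}+O(k^{-2}\ln k)\hbox{ on }|z|=c,\qquad\mu=O(lL^{-2}).$$
By Lemma \ref{L1}, $H\to h$ in $B_c$.

Formulas \eqref{far} and \eqref{force}, on the circles $|z-a_j|=l/3$, now give \eqref{four} with $\varsigma=l^2+L^{-2}$. By \eqref{shape}, on $|z|=c$,
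$$F=H+\frac2z+\frac{\mu'}{z^2}+\frac{3\tau}{z^4}+O(l^4+k^{-2}\ln k),\qquad\mu'=O(\varsigma l).$$
Since $H(0)\mu'=O(\varsigma^2)$, formula \eqref{poho} yields
$$k^2\int_{B_c}w^2=8\pi+6\pi H''(0)\tau+O(l^4+L^{-4}+k^{-2}\ln k).$$
The error is $o(l^3+L^{-4}\ln L)$, because $l^3+L^{-4}\ge k^{-12/7}$. On the other hand $l^2\beta_0\to0$ and $l^2|\beta_j|\to\frac23$ for $j\ge1$, so $l^4B\to\frac43$. Comparing with \eqref{main}, we obtain
$$(6\pi h''(0)+o(1))\,\tau=(48\pi+o(1))\,L^{-4}\ln L .$$
This is the first formula of Theorem \ref{T3}. It implies $\ln L\sim\frac37\ln k$, and the second formula follows.

\medskip\noindent We finally prove Theorem \ref{T4}. Let $\varepsilon=1/k$. In a star-shaped domain every sequence of solutions subconverges, in $C^1$ up to the boundary and away from finitely many interior points, to an $S^1$-valued map \cite[Ch.~X]{BBH}. So in a fixed annulus $r_0\le|x|\le1$ away from the vortices we have $u_k=\rho e^{i(d\theta+\psi)}$, with $\nabla\psi$ bounded and $\psi=0$ on $|x|=1$. The maximum principle in the equation for $\rho$ gives $w=O(\varepsilon^2)$ there. Fix $r_1\in(r_0^{1/4},1)$, set $t=\ln|x|$, and define on the circle $|x|=r_1$
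$$\delta=\max|\nabla\psi|,\qquad\mathcal I=\int_0^{2\pi}(\psi_t^2-\psi_\theta^2)\,d\theta,\qquad\mathrm{Err}=\varepsilon^2\delta^2+\varepsilon^4 .$$
By \eqref{far}, $w=\varepsilon^2r_1^{-2}((d+\psi_\theta)^2+\psi_t^2)+O(\varepsilon^4)$ on this circle. With $D'=B_{kr_1}$, the real part of \eqref{poho} reads
$$\int_{D'}w^2=\int_0^{2\pi}\Big(|\partial_\theta u_k|^2-|\partial_tu_k|^2+\frac{k^2r_1^2}2w^2\Big)d\theta=2\pi d^2-\mathcal I-\frac{\pi d^4\varepsilon^2}{r_1^2}+O(\mathrm{Err}),$$
since the terms linear in $\psi_\theta$ integrate to zero. In \eqref{area} we have
$$\Phi_\theta=\frac{i\varepsilon}{r_1}e^{-i\theta}\big((d+\psi_\theta+i\psi_t)^2+O(\varepsilon^2)\big).$$
If $\hat\Phi_m$ are the Fourier coefficients of $\Phi_\theta$, then
$$\frac1{2i}\oint\bar\Phi\,d\Phi=\pi\sum_{m\ne0}\frac{|\hat\Phi_m|^2}m=-\frac{\pi d^4\varepsilon^2}{r_1^2}+O(\mathrm{Err}).$$
Subtracting, we find
\begin{equation}\label{disc}
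\int_{D'}Q=2\pi d^2-\mathcal I+O(\mathrm{Err}).
\end{equation}

\medskip\noindent We bound $\mathcal I$ from below in two ways. The first is Mironescu's division argument \cite{Mir2}. Let $\Sigma(|x|)e^{id\theta}$ be the radial solution of \eqref{GL}, whose profile is increasing \cite{HeHe}. The quotient $v=u_k/\Sigma$ solves
$$v_{tt}+2\frac{\Sigma_t}\Sigma v_t+v_{\theta\theta}+d^2v+k^2e^{2t}\Sigma^2(1-|v|^2)v=0 .$$
Multiplying by $v_t$ shows that
$$\int_0^{2\pi}\Big(|v_t|^2-|v_\theta|^2+d^2|v|^2-\frac{k^2e^{2t}\Sigma^2}2(1-|v|^2)^2\Big)d\theta$$
is non-increasing in $t$. It is non-negative at $|x|=1$, hence also at $|x|=r_1$. The bootstrap of Lemma \ref{L1} applies to the radial solution as well, so $|v|^2=1+O(\varepsilon^2\delta+\varepsilon^4)$ and $\nabla|v|=O(\varepsilon^2)$ on that circle. We deduce that
\begin{equation}\label{low1}
\mathcal I\ge-C\,\mathrm{Err}.
\end{equation}

For the second bound, let $\psi_0=\sum_mc_m\frac{\sinh mt}me^{im\theta}$ be the harmonic function in the annulus with the boundary values of $\psi$; the term $m=0$ is $c_0t$. Then $|c_m|\le Cr_0^{|m|}$. Put $\nu^2=2\pi\sum|c_m|^2$. Since $\Delta\psi=\div(w\nabla\varphi)$, we have $\psi-\psi_0=O(\varepsilon^2)$ in $H^1$, and then in $C^1_{\rm loc}$ by Lemma \ref{L1}. Using $|c_m|\le C\nu^{3/4}r_0^{|m|/4}$, we get
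\begin{equation}\label{low2}
\mathcal I=\nu^2+O(\varepsilon^2\delta+\varepsilon^4),\qquad\delta\le C(\nu^{3/4}+\varepsilon^2).
\end{equation}
If $\delta\le\varepsilon$, then $\mathrm{Err}\le2\varepsilon^4$ and we use \eqref{low1}. If $\delta>\varepsilon$, then $\nu^2\ge c\delta^{8/3}\geq c\varepsilon^{5/3}\delta$, which dominates all the errors in \eqref{disc} and \eqref{low2}. In both cases
\begin{equation}\label{up}
\int_{D'}Q\le2\pi d^2+Ck^{-4}.
\end{equation}

\medskip\noindent Suppose now that $K\ge d^2$. By Proposition \ref{P}, \eqref{disc} and \eqref{low2}, we have $2\pi K=2\pi d^2-\nu^2+o(1)$, so $K=d^2$ and $\nu\to0$. By Lemma \ref{L1}, $f_\ua\to d/z$ in the annulus. This forces $l\to0$, since otherwise the limit of $f_\ua$ would have $K$ poles in the ball. Proposition \ref{P} and Lemma \ref{L3} then give
$$\int_{D'}Q\ge2\pi d^2+cL^{-4}\ln L .$$
As $L\le2k$ and $L\to\infty$, this contradicts \eqref{up}. Theorem \ref{T4} is proved.

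\end{document}
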